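\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin=3.2cm,hmargin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\pl}{\preccurlyeq}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\arcsinh}{arcsinh}

\title{Limit laws for extremal distances on random hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to an additive error tending to zero, the extremal distances on a Weil--Petersson random hyperbolic surface of large genus $g$. The diameter minus $\log(g\log g)$ converges in distribution. It is asymptotically an explicit function of the systole, with a transition when the systole equals $2\arcsinh 1$. The largest embedded ball has radius $\frac12\log(8g\log g)+o(1)$, and the distance between two typical points has Gumbel fluctuations around $\log(4g)$. The proofs resemble the peeling by layers of random planar maps, with twists along long random geodesics taking the place of the spatial Markov property.
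\end{abstract}

\section{Introduction}

The peeling process is a basic tool for measuring distances on a random surface. One reveals a metric ball a little at a time, and uses the fact that the law of the next step depends on the past only through the perimeter. The method originates in the work of Watabiki \cite{Wat} and Angel \cite{Ang}. Curien and Le Gall \cite{CLG} used its layer-by-layer version to obtain limit theorems, with explicit constants, for balls in infinite random planar maps. In this paper we also grow balls layer by layer, in a smooth model.

Let $S_g$ be a closed hyperbolic surface of genus $g$, sampled from the Weil--Petersson probability measure $\P$ on moduli space. Comparing areas shows that $\diam(S_g)\geq\log g$, and Mirzakhani \cite{Mir13} proved that $\diam(S_g)\leq 40\log g$ with high probability. Wu and Xue \cite{WX} lowered the constant to $4+\ve$, by combining a bound on the spectral gap with an observation of Magee. With the optimal spectral gap of Anantharaman and Monk \cite{AM}, the same argument gives $2+\ve$, and it can give no more. The first order of the diameter is known for several combinatorial models of hyperbolic surfaces \cite{BCP1,BCP2,Mat}, where one can explore the surface by revealing its building blocks one at a time.

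\paragraph{The diameter.} Our first theorem identifies the limit law of the diameter, with no rescaling. Write $\sys(S_g)$ for the length of a shortest closed geodesic, and set
$$\mathsf{d}(s)=\log\frac{2\pi}{\arctan\big(\min\{1,\sinh(s/2)\}\big)},\qquad s>0.$$

\begin{theorem}[Limit law of the diameter]\label{thm:diam}
We have the convergence in probability
$$\diam(S_g)-\log(g\log g)-\mathsf{d}(\sys(S_g))\xrightarrow[g\to\infty]{(P)}0.$$
Consequently, $\diam(S_g)-\log(g\log g)$ converges in distribution to a variable $\Delta\geq\log 8$ such that, for $t\geq\log8$,
$$\P(\Delta\leq t)=\exp\Big(-\int_0^{s(t)}\frac{\cosh u-1}{u}\,\mathrm{d}u\Big),\qquad s(t)=2\arcsinh\tan(2\pi e^{-t}).$$
\end{theorem}

The second assertion follows from the first one and from the limit law of the systole, due to Mirzakhani and Petri \cite{MP}. The function $\mathsf d$ equals $\log 8$ on $[2\arcsinh1,\infty)$, so $\Delta$ has an atom at $\log 8$, of mass about $0.41$. The two regimes come from a competition between two kinds of pairs of points. There are about $g^2$ pairs of ordinary points. There are only about $g$ pairs with one point on the systole, but balls centered on the systole have a smaller perimeter.

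Theorem \ref{thm:diam} also shows that the minimal diameter in genus $g$ is at most $\log g+\log\log g+\log8+o(1)$. This minimum is asymptotic to $\log g$ by \cite{BCP2}, and Mathien and Petri \cite{MaP} recently bounded it by $\log g+25\log\log g+O(1)$.

\paragraph{The largest embedded ball.} Let $\inj(x)$ be the injectivity radius at $x$. Mirzakhani \cite{Mir13} showed that its maximum over $S_g$ is of order $\log g$. It turns out that this maximum does not fluctuate.

\begin{theorem}[Largest embedded ball]\label{thm:ball}
We have
$$\max_{x\in S_g}\inj(x)-\frac12\log(8g\log g)\xrightarrow[g\to\infty]{(P)}0.$$
\end{theorem}

In particular, when $\sys(S_g)\geq2\arcsinh1$, the diameter is twice the radius of the largest embedded ball, up to $o(1)$.

\paragraph{Typical distances.} The same estimates give the law of the distance between typical points. See \cite{Lio} for the first order of this distance in triangulations of high genus.

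\begin{theorem}[Two-point function]\label{thm:typ}
For every $t\in\mathbb R$, the proportion of pairs $(x,y)\in S_g\times S_g$ such that $d(x,y)>\log(4g)+t$ converges in probability to $\exp(-e^t)$.
\end{theorem}

\paragraph{Peeling by layers.} Let us describe the method informally. Grow two balls around random points $x$ and $y$, increasing the sum $L$ of their radii by a small amount $\eta$ at each step. We show that, if the balls have not yet met and have perimeters $P_x$ and $P_y$, they meet during the next step with probability close to
\begin{equation}\label{eq:heur}
\eta\,\frac{P_xP_y}{\pi A},\qquad\text{where }A=4\pi(g-1)\text{ is the total area}.
\end{equation}
As in \cite{CLG}, the transition depends only on the perimeters, and distances are obtained by summing over layers. The difficulty is that we need \eqref{eq:heur} with its exact constant, conditionally on events of probability as small as $g^{-4}$. There is no exact spatial Markov property for metric balls. We use instead the fact that the Weil--Petersson measure is invariant when the surface is cut along a simple closed geodesic and glued back with a twist. A twist along a long geodesic tangent to both balls brings them into contact without modifying them.

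Several ingredients come from elsewhere. Growing two balls until they meet is the approach of Bollob\'as and Fernandez de la Vega \cite{BF} to random regular graphs. Our use of twists is a continuous form of the switching method for these graphs, see \cite{MWW}. Producing closed geodesics from the mixing of the geodesic flow goes back to Margulis, and is used in a quantitative form by Kahn and Markovic \cite{KM}. Bounding the number of subsurfaces filled by short curves follows \cite{MP,WX}.

Section \ref{sec:prel} contains estimates on the growth of balls. Section \ref{sec:twist} constructs the random twists. Section \ref{sec:layers} gives the rigorous form of \eqref{eq:heur}, and the three theorems are derived in Section \ref{sec:appl}.

\section{Preliminaries}\label{sec:prel}

We write $S=\Gamma\backslash\H$ for a closed oriented hyperbolic surface of genus $g$, and $|B|$ for the area of a set $B$. An \emph{arc} is a geodesic segment in $S$, not necessarily simple or minimizing. A \emph{loop} is a nonconstant arc with equal endpoints. Thus $2\inj(x)$ is the length of a shortest loop at $x$, and $\inj$ is $1$-Lipschitz. Lengths are denoted by $\ell$ and lifts to $\H$ by a tilde.

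We fix $\sigma\in(0,1)$ and $\kappa\in(0,10^{-4})$, and set
$$\Lambda=\log g,\qquad w=\kappa\Lambda,\qquad J=e^{w/100},\qquad \eta=\Lambda^{-3},\qquad T=\Lambda^2.$$
Constants may depend on $\sigma$ and $\kappa$, and $g$ is always large. The notation $a\pl b$ means that $a\leq\Lambda^Cb$ for some constant $C$. Note that $a\pl e^{-w/10}$ implies $a\leq\eta$.

\subsection{Known results}

We use the following facts.
\begin{enumerate}
\item[(F1)] The twist along a simple closed curve preserves the Weil--Petersson volume \cite{Wol}.
\item[(F2)] With probability tending to $1$, the first nonzero Laplace eigenvalue satisfies $\lambda_1\geq1/500$ \cite{Mir13}.
\item[(F3)] $\P(\sys\geq s)\to\exp(-\int_0^s(\cosh u-1)\,\mathrm du/u)$ for every $s>0$ \cite{MP}.
\item[(F4)] With probability tending to $1$, for every $x\in S$, all loops at $x$ of length at most $w$ are homotopic to powers of the shortest one \cite{MT}.
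\item[(F5)] Let $a_t$ be the geodesic flow on $T^1S$, and let $\mathrm du$ be the Liouville measure, of total mass $2\pi A$. There are absolute constants $C,\delta>0$ such that, if $\lambda_1\geq10^{-3}$, then for smooth $F_1,F_2$ and $t\geq1$,
$$\Big|\int F_1(u)F_2(ua_t)\,\mathrm du-\frac1{2\pi A}\int F_1\int F_2\Big|\leq Ce^{-\delta t}\|F_1\|\,\|F_2\|.$$
Here $\|F\|$ is the sum of the $L^2$ norms of $F$ and of its first three derivatives along the circle fibers \cite{Rat,Mth}.
\item[(F6)] Fix a topological type of families of $n$ disjoint simple closed geodesics, cutting $S$ into pieces of signatures $(g_i,n_i)$. For $F\geq0$, the expected sum of $F(\ell_1,\ldots,\ell_n)$ over the families of this type is at most
$$\frac1{V_{g,0}}\int F(\ell)\prod_iV_{g_i,n_i}(\ell^{(i)})\,\ell_1\cdots\ell_n\,\mathrm d\ell,$$
where $\ell^{(i)}$ lists the boundary lengths of the $i$-th piece and the volumes $V_{h,n}(\ell)$ are polynomials \cite{Mir07}. Writing $V_{h,n}=V_{h,n}(0)$, we have $V_{h,n}(\ell)\leq e^{\sum\ell_i/2}V_{h,n}$ \cite{Mir13}. For fixed $n$, we have $V_{h,n}\asymp(2h-3+n)!\,(4\pi^2)^{2h-3+n}/\sqrt{h+1}$ \cite{MZ}.
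\end{enumerate}
The last estimate implies that, for fixed $j\geq0$ and $n_1,\ldots,n_q$,
\begin{equation}\label{eq:vol}
\sum\ \prod_{i=1}^qV_{g_i,n_i}\leq Cg^{-j}V_{g,0},
\end{equation}
where the sum is over the genera for which the numbers $2g_i-2+n_i$ are positive and add up to $2g-2-j$. Indeed, there are $O(g^{q-1})$ terms, one of the $g_i$ is of order $g$, and $\prod(2g_i-3+n_i)!\leq(2g-2-j-q)!$.

\begin{lemma}\label{lem:thin}
For every $R\geq1$, we have $\E\big[|\{\inj\leq R\}|\big]\leq CR^2e^{2R}$.
\end{lemma}

\begin{proof}
If $\inj(x)\leq R$, a shortest loop at $x$ is simple, and is freely homotopic to a simple closed geodesic of length $\ell\leq2R$. In the associated annular cover, $x$ lifts to a point at a distance $\rho$ from the core such that $\sinh(\ell/2)\cosh\rho\leq\sinh R$. These points cover an area at most $2\ell\sinh R/\sinh(\ell/2)$. By (F6) and \eqref{eq:vol} with $j=0$, the expectation is at most $Ce^R\int_0^{2R}\ell^2e^\ell/\sinh(\ell/2)\,\mathrm d\ell$.
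\end{proof}

\subsection{Counting arcs}

We say that $S$ is \emph{tame} if $\sys\geq\sigma$ and if, for every $x$, the loops at $x$ of length at most $w$ generate a cyclic (possibly trivial) group. In that case a disc of radius $w/2$ in $\H$ contains $O(w)$ lifts of any point, and a unit disc contains $O(1)$ lifts. Let $N(p,q,t)$ be the number of arcs from $p$ to $q$ of length at most $t$.

\begin{proposition}\label{prop:sparse}
There is a constant $C_0$ such that, outside an event of probability at most $g^{-31}$, every tame surface satisfies
\begin{equation}\label{eq:sparse}
N(p,q,t)\leq\Lambda^{C_0}\big(1+Je^t/g\big)\qquad\text{for all }p,q\in S\text{ and }t\geq0.
\end{equation}
\end{proposition}

\begin{proof}
Set $t_0=\log(g/J)=(1-\kappa/100)\Lambda$. If $t\geq t_0$ and $d(\wt p,\wt q)\leq t$, then $B(\wt q,t_0)\cap B(\wt p,t-t_0+2)$ contains a unit disc. Integrating over the second ball gives $N(p,q,t)\leq Ce^{t-t_0}\sup_{p'}N(p',q,t_0)$. It is therefore enough to prove that $N(p,q,t_0)\pl1$. We may assume that $d(p,q)\leq t_0$.

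\emph{Step 1: an embedded graph.} Consider the set of all lifts of $p$ and $q$. Join two of them by a segment if it has length at most $t_0$ and if the closed disc having this segment as a diameter contains no third lift. Two such segments cannot cross, since the endpoint nearest to the crossing would lie in the disc of the other segment. Any two lifts at distance at most $t_0$ are connected in the resulting graph. This follows by induction on their distance, because a third lift in their disc is strictly closer to both. The graph projects to a connected graph $H$ embedded in $S$, with at most two vertices.

\emph{Step 2: $H$ has few edges.} Let $n_0=\lceil4000/\kappa\rceil$, and suppose that $H$ has a connected subgraph with $n_e=3n_0+6$ edges and $n_v\leq2$ vertices. Let $Y$ be the union of a regular neighborhood of this subgraph and of the $n_f$ complementary components that are discs. Each disc has at least three sides, so $3n_f\leq2n_e$, and $j=-\chi(Y)=n_e-n_v-n_f$ lies between $n_0$ and $3n_0+6$. The number of edge sides along $\partial Y$ is at most $2n_e-3n_f\leq2(j+2)$.

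Add to $Y$ the complementary annuli and straighten its boundary. We obtain a connected subsurface with Euler characteristic $-j$ and geodesic boundary of length at most $2(j+2)t_0$. We apply (F6), bounding the volume of this subsurface by a polynomial and the other volumes by \eqref{eq:vol}. The expected number of such subsurfaces is
$$\pl\sum_{j=n_0}^{3n_0+6}e^{(j+2)t_0}g^{-j}\pl g^{2-\kappa n_0/100}\leq g^{-38}.$$
So, outside an event of probability $g^{-31}$, the graph $H$ has fewer than $3n_0+6$ edges for all $p$ and $q$.

\emph{Step 3: growth of a subgroup of bounded rank.} Let $\Gamma'\subset\Gamma$ be the stabilizer of the component of the lifted graph that contains $\wt p$. The lifts of $q$ counted by $N(p,q,t_0)$ belong to one orbit of $\Gamma'$, and we may assume that $\Gamma'$ is nontrivial. As a quotient of $\pi_1(H)$, this group has bounded rank. It thus has infinite index, and the convex hull $\mathcal C$ of its limit set satisfies $|\Gamma'\backslash\mathcal C|\leq C$ by the Gauss--Bonnet formula. The nearest-point projection onto $\mathcal C$ is equivariant and $1$-Lipschitz. So it suffices to cover $\mathcal C\cap B(o,t_0)$, for $o\in\mathcal C$, by a number $\pl1$ of unit discs.

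Consider first the convex set $\mathcal K=\mathcal C\cap B(o,w/2)$. By tameness, $|\mathcal K|\leq Cw$. Its boundary has total curvature $2\pi+|\mathcal K|$, and can be cut into $Cw$ pieces of total curvature at most $1$. Along such a piece, the angle between the tangent and the direction pointing away from the starting point stays below $1$, since this angle does not increase along geodesics. Each piece therefore has length at most $w/\cos1$, and $\partial\mathcal K$ has length at most $Cw^2$. Hence the unit neighborhood of $\mathcal K$ has area at most $Cw^2$, and $\mathcal K$ is covered by $Cw^2$ unit discs centered in $\mathcal C$.

By convexity, increasing $t$ by $w/2-1$ multiplies the number of such discs needed to cover $\mathcal C\cap B(o,t)$ by at most $Cw^2$. We reach $t_0$ in at most $3/\kappa$ steps, which completes the proof.
\end{proof}

We say that $S$ is \emph{regular} if it is tame and satisfies \eqref{eq:sparse}, $\lambda_1\geq10^{-3}$ and $|\{\inj\leq10w\}|\leq e^{40w}$. We set $Z=\{\inj\leq9w\}$. On a regular surface, a $1$-separated subset of $Z$ has at most $Ce^{40w}$ points. Moreover, summing \eqref{eq:sparse} over unit intervals gives, for $s\in\{\frac12,1\}$ and $0\leq t_1\leq t_2\leq3T$,
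\begin{equation}\label{eq:sum}
\sum_{\substack{\alpha\text{ arc from }p\text{ to }q\\ t_1\leq\ell(\alpha)\leq t_2}}e^{-s\ell(\alpha)}\ \pl\ e^{-st_1}+\frac Jg\,e^{(1-s)t_2}.
\end{equation}

Regularity is not exactly preserved by the twists that we will perform. For this reason we work with the weight
$$\Psi(S)=\mathbf 1_{\{S\text{ tame}\}}\exp\Big(-\Lambda^2\big(\tfrac1{500}-\lambda_1\big)_+-e^{-30w}\,|\{\inj\leq10w\}|\Big).$$
Given $S$, let $x_1,\ldots,x_4$ be independent uniform points, called the \emph{marked points}. We write $\Q$ for the law of $(S,x_1,\ldots,x_4)$ multiplied by the density $\Psi(S)$. By (F2), (F4), Lemma \ref{lem:thin} and Proposition \ref{prop:sparse},
\begin{equation}\label{eq:Q}
\E\big[|\Psi-\mathbf 1_{\{\sys\geq\sigma\}}|\big]\longrightarrow0,\qquad\Q(S\text{ is not regular})\leq g^{-30}.
\end{equation}
By (F3), the total mass of $\Q$ is bounded away from $0$.

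\subsection{The perimeter of balls}

Let $S$ be tame and $x\in S$. A direction at $x$ is \emph{free} if every point of the corresponding ray from $\wt x$ is strictly closer to $\wt x$ than to the other lifts of $x$ lying within distance $w$ of $\wt x$. If $\inj(x)>w/2$, all directions are free. Otherwise these lifts have the form $\beta^n\wt x$, where $\beta$ corresponds to a shortest loop. For every $o\in\H$, the sequence $\cosh d(o,\beta^n\wt x)$ is convex in $n$. So only $n=\pm1$ matter, and they exclude two disjoint intervals of directions, each of length $2\arccos\tanh\inj(x)$. The proportion of free directions is thus
$$\cc(x)=\begin{cases}\frac2\pi\arctan\sinh\inj(x)&\text{if }\inj(x)\leq w/2,\\ 1&\text{otherwise.}\end{cases}$$
It is bounded below in terms of $\sigma$. The next lemma shows in particular that the remaining lifts have little effect, so that a ball of radius $r\approx\Lambda/2$ centered at $x$ has perimeter close to $\cc(x)\pi e^r$.

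\begin{lemma}\label{lem:dir}
Let $S$ be regular, $\wt x\in\H$ and $p\in S$. Let $r\in[0.4\Lambda,0.6\Lambda]$, $\rho\in[0,0.7\Lambda]$ and $t_1\geq0$. Let $\wt z$ be uniform on the circle of radius $r$ about $\wt x$. The probability that $d(\wt z,\wt p)\leq\rho$ for some lift $\wt p$ with $d(\wt x,\wt p)\geq t_1$ is $\pl e^{(\rho-r-t_1)/2}+g^{-1/4}$.
\end{lemma}

\begin{proof}
If $t=d(\wt x,\wt p)$ and $\psi$ is the angle at $\wt x$, then $\cosh d(\wt z,\wt p)=\cosh(r-t)+2\sinh r\sinh t\sin^2(\psi/2)$. Hence $d(\wt z,\wt p)\leq\rho$ forces $|t-r|\leq\rho$ and $|\psi|\leq Ce^{(\rho-r-t)/2}$. Now apply \eqref{eq:sum} with $s=1/2$ and $t_2=r+\rho$, and note that $Je^\rho/g\leq g^{-1/4}$.
\end{proof}

\section{Twisting along random geodesics}\label{sec:twist}

\subsection{Isolated geodesics}

A closed geodesic $\gamma$ is \emph{isolated} if it is primitive, if $T\leq\ell(\gamma)\leq3T$, and if any two of its lifts are at distance more than $2w$. It is then simple, and its $w$-neighborhood is an embedded collar. A twist along $\gamma$ preserves this property. It also preserves distances to $\gamma$ and all arcs that avoid $\gamma$.

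\begin{lemma}\label{lem:stable}
Let $S'$ be obtained from $S$ by a twist along an isolated geodesic $\gamma$. Then $\sys(S')\wedge w=\sys(S)\wedge w$ and $\Psi(S')=(1+O(\eta))\Psi(S)$.
\end{lemma}

\begin{proof}
A loop of length at most $w$ meeting $\gamma$ would lie in the collar, which is impossible because $\ell(\gamma)>w$. So $S$ and $S'$ have the same loops of length at most $w$, with the same holonomies. This gives the first claim, and shows that $S'$ is tame if and only if $S$ is. The set $\{\inj\leq10w\}$ can change only within distance $10w$ of $\gamma$, so its area changes by $O(Te^{10w})$.

It remains to compare the eigenvalues. On $S'$, set
$$\psi=\min\big\{\pi/2,\ 2\big(e^{-d(\cdot,\gamma)/10}-e^{-w/10}\big)_+\big\}.$$
Then $|\nabla\psi|\leq(\psi+2e^{-w/10})/10$, and hence $|\nabla\psi|^2\leq\frac1{20}\sin^2\psi+e^{-w/5}$. For a smooth function $F$ on $S'$, we have the usual localization identity
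$$\int|\nabla F|^2=\int|\nabla(F\cos\psi)|^2+\int|\nabla(F\sin\psi)|^2-\int|\nabla\psi|^2F^2.$$
The function $F\cos\psi$ vanishes near $\gamma$ and may be viewed on $S$. If $\int F\cos\psi=0$, the first term is thus at least $\lambda_1(S)\int F^2\cos^2\psi$. The function $F\sin\psi$ is supported in the collar, and the spectrum of a hyperbolic cylinder starts at $1/4$. So the second term is at least $\frac14\int F^2\sin^2\psi$. By the max-min principle, $\lambda_1(S')\geq\min\{\lambda_1(S),1/5\}-e^{-w/5}$. The same holds with $S$ and $S'$ exchanged, and the lemma follows.
\end{proof}

\subsection{The switching}

We identify $T^1S$ with $\Gamma\backslash G$, where $G=\mathrm{PSL}_2(\mathbb R)$. Let $\phi$ be a smooth probability density on $G$, invariant under inversion and supported in the $\eta^2$-neighborhood $U$ of the identity, whose derivatives of order at most three are $\pl1$. Let $f$ be $2\pi A$ times the density of $ba_Tb'$, where $b$ and $b'$ are independent with density $\phi$. Since $U^2\cap a_TU^2a_{-T}$ has volume $O(e^{-T})$,
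\begin{equation}\label{eq:f}
f\pl ge^{-T}.
\end{equation}

Let $S$ be tame, and let $u,u'\in T^1S$ have base points $z,z'$. A \emph{bridge} from $u$ to $u'$ is an element $h\in G$ such that $uh=u'$ and $f(h)>0$. We give it the mass $f(h)$ and identify it with the arc from $z$ to $z'$ that it determines. This arc has length $T+O(\eta^2)$, and its end tangents are within $O(\eta^2)$ of $u$ and $u'$. Setting $\phi_u(ub)=\phi(b)$, the total mass of bridges is
$$K(u,u')=2\pi A\int\phi_u(v)\,\phi_{u'}(va_T)\,\mathrm dv.$$
We always have $K\pl g$. Since $T=\Lambda^2$, (F5) gives
\begin{equation}\label{eq:K}
K(u,u')=1+O(\eta)\qquad\text{for all }u,u',\text{ if }S\text{ is regular}.
\end{equation}

A bridge $h_1$ from $u$ to $u'$ and a bridge $h_2$ from $u'$ to $u$ form a closed curve, which turns by $O(\eta^2)$ at its two corners. It therefore stays within $O(\eta^2)$ of the oriented closed geodesic $\gamma$ in its free homotopy class. Let $v=\dot\gamma(s)$ and $v'=\dot\gamma(s+t)$ be the unit tangents at the orthogonal projections of the two corners, taken in $\H$. They are within $O(\eta^2)$ of $u$ and $u'$, and we have $t=T+O(\eta^2)$ and $\ell(\gamma)=2T+O(\eta^2)$. We let $\nu_S$ be the image of the measure
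$$\mathrm du\,\mathrm du'\sum_{h_1,h_2}f(h_1)f(h_2)$$
under the map to $(\gamma,v,v')$, restricted to isolated geodesics $\gamma$. By \eqref{eq:K}, if $S$ is regular and $W^+$ is the $C\eta^2$-neighborhood of a set $W\subset T^1S\times T^1S$,
\begin{equation}\label{eq:nu}
\nu_S\big((v,v')\in W\big)\leq(1+O(\eta))\,\mathrm{vol}(W^+).
\end{equation}

The \emph{switching} $\tau$ cuts $S$ along $\gamma$ and glues the left side of $\gamma(s+\cdot)$ to the right side of $\gamma(s+t+\cdot)$. The marked points are carried along, and $\gamma$, $v$, $v'$ are read on the left side. Thus the new surface looks on the left of $v$ as $S$ did on the left of $v$, and it looks on the right of $v$ as $S$ did on the right of $v'$. The map $\tau$ is a bijection. The following proposition is our substitute for the spatial Markov property.

\begin{proposition}\label{prop:switch}
Let $\mathbf M$ be the measure on tuples $(S,x_1,\ldots,x_4,\gamma,v,v')$ obtained by integrating $\nu_S$ against $\Q$. For every measurable set $W$, we have $\mathbf M(\tau W)=(1+O(\eta))\mathbf M(W)$. Moreover, $\mathbf M(S\text{ is not regular})\leq g^{-26}$.
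\end{proposition}

\begin{proof}
A quadruple $(u,u',h_1,h_2)$ is the same as a $\Gamma$-orbit of triples $(\wt u,\wt u',\beta)\in G\times G\times\Gamma$, with $h_1=\wt u^{-1}\wt u'$ and $h_2=\wt u'^{-1}\beta\wt u$. The geodesic $\gamma$ corresponds to the conjugacy class of $\beta$. A primitive class contributes the measure
$$f(\wt u^{-1}\wt u')\,f(\wt u'^{-1}\beta\wt u)\,\mathrm d\wt u\,\mathrm d\wt u'\qquad\text{on }\langle\beta\rangle\backslash(G\times G).$$
Up to conjugation in $G$, this measure depends only on $\ell(\gamma)$, and it is invariant under translations along the axis of $\beta$. Consequently
$$\nu_S=\sum_{\gamma\text{ isolated}}\mathrm ds\;\omega_{\ell(\gamma)}(\mathrm dt),$$
where the measures $\omega_\ell$ do not depend on $S$. By (F1), the twist by any given amount preserves $\P(\mathrm dS)$ times the counting measure on oriented simple closed geodesics. It also preserves $\ell(\gamma)$, isolation, the measure $\mathrm ds$ and the area. So $\tau$ preserves the measure defined with $\P$ in place of $\Q$, and Lemma \ref{lem:stable} gives the first claim. The second one follows from \eqref{eq:Q}, since the mass of $\nu_S$ is at most $(2\pi A)^2\sup K\pl g^3$.
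\end{proof}

\subsection{Where the random geodesic goes}

Let $\gamma_z$ and $\gamma_{z'}$ be the portions of $\gamma$ of length $T+20$ centered at $v$ and at $v'$. They cover $\gamma$. Given a lift $\wt z$, we write $\wt\gamma_z$ for the lift of $\gamma_z$ whose center is next to $\wt z$, and similarly for $z'$.

\begin{lemma}\label{lem:avoid}
Let $S$ be regular and fix $u,u'$. Each of the following properties holds except for pairs of bridges of total mass at most $\eta$.
\begin{enumerate}
\item[\rm(i)] For given $p\in S$ and $\rho\in[0,0.7\Lambda]$, the segment $\wt\gamma_z$ stays at distance more than $\rho$ from every lift $\wt p$ such that $d(\wt z,\wt p)\geq\rho+w/4$. The same holds for $z'$.
\item[\rm(ii)] If $z$ and $z'$ are at distance at least $50w$ from $Z$ and from each other, then $\gamma$ is isolated.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Consider the bridges whose direction at $z$ lies in a given interval of length $e^{-s}$, where $0\leq s\leq2T/3$. When they are lifted at $\wt z$, their other endpoints lie within distance $T-s+O(1)$ of a single point. By \eqref{eq:sparse} and \eqref{eq:f}, their mass is $\pl Je^{-s}$.

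Suppose that $\wt\gamma_z$ passes within distance $\rho$ of $\wt p$, and set $t=d(\wt z,\wt p)$. Then $t\leq T/2+\Lambda$, and one of the two lifted bridges at $\wt z$ passes within distance $\rho+1$ of $\wt p$. This confines its direction to an interval of length $Ce^{\rho-t}$. By \eqref{eq:K} and \eqref{eq:sum}, the exceptional mass is $\pl Je^{-w/4}+J^2e^\rho/g$.

(ii) Let $\mathcal N$ be a maximal $1$-separated subset of $S$. If $\gamma$ is not isolated, two points of the closed curve formed by the bridges are joined by a path of length at most $2w+1$ that is not homotopic to a path along the curve. This covers the cases where $\gamma$ is not simple or not primitive. Choose $p\in\mathcal N$ within distance $1$ of the middle of this path. At each of the two points, insert a detour to $p$ along the path, and then straighten. The two bridges are cut in this way into four arcs, whose lengths satisfy $t_1+\cdots+t_4\leq2T+4w+O(1)$. These arcs determine the pair of bridges, whose mass is $\pl g^2e^{4w}\prod e^{-t_i}$ by \eqref{eq:f}.

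Each bridge contributes an arc of length at least $T/4$. By \eqref{eq:sum}, summing $e^{-t_i}$ over the choices of such an arc gives $\pl J/g$. The exceptional mass is therefore $\pl J^2e^{4w}\Sigma$, where $\Sigma$ is the sum of $e^{-t-t'}$ over $p$ and the two remaining arcs, of lengths $t$ and $t'$. We check that $\Sigma\pl e^{-6w}$. Since the lifts of $\mathcal N$ are $\sigma$-separated, the sum of $e^{-\ell(\alpha)}$ over all arcs $\alpha$ from $\{z,z'\}$ to $\mathcal N$ of length at most $3T$ is $O(T)$. There are two cases.

Suppose first that both remaining arcs join $\{z,z'\}$ to $p$. They form either a path from $z$ to $z'$ or a noncontractible closed path through $z$ or $z'$. By our assumption, one of them has length at least $6w$. We sum over this arc with $p$ fixed, using \eqref{eq:sum}, and then over $p$ and the other arc. The result is $\pl e^{-6w}$.

Otherwise, one arc joins $\{z,z'\}$ to $p$ and the other one is a loop at $p$. Loops of length at least $6w$ contribute $\pl e^{-6w}$ in the same way. For shorter loops, $p$ is one of the at most $Ce^{40w}$ points of $\mathcal N\cap Z$, and the first arc has length at least $50w$. By \eqref{eq:sum}, their contribution is $\pl e^{-10w}$.
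\end{proof}

\section{Distances in the peeling by layers}\label{sec:layers}

\subsection{Peeling one layer}

We treat distances and injectivity radii together. Either $x$ and $y$ denote two different marked points and $k=1$, or they denote the same marked point and $k=2$. Let $D=D(x,y)$ be the length of a shortest nonconstant arc from $x$ to $y$. Thus $D=d(x,y)$ almost surely if $k=1$, and $D=2\inj(x)$ if $k=2$. We set
$$m(L)=\frac{\pi e^L}{A}=\frac{e^L}{4(g-1)},$$
and call $L$ \emph{admissible} if $|L-\Lambda|\leq4\log\Lambda$.

Let $\mathcal F$ be the $\sigma$-field generated by $\sys\wedge w$ and the variables $\inj(x_i)\wedge11w$ and $d(x_i,x_j)\wedge0.7\Lambda$. These variables are unchanged by a twist along an isolated geodesic that lies at distance at least $0.4\Lambda$ from the marked points. For second moment computations we must also allow conditioning on a second pair. We call an event \emph{stable} if it belongs to $\mathcal F$, or if it is the intersection of an event of $\mathcal F$ with
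\begin{equation}\label{eq:spect}
\{D(x',y')>L',\ d(y',\{x,y\})\geq3w\},
\end{equation}
where $x',y'$ are marked points and $L'$ is admissible. Here is the rigorous form of \eqref{eq:heur}.

\begin{proposition}[One layer]\label{prop:layer}
Let $L$ be admissible.
\begin{enumerate}
\item[\rm(i)] If $E$ is a stable event on which $\cc(x)\cc(y)\geq\cc_0$, then
$$\Q(E,\ L-\eta<D\leq L)\geq(1-C\eta)\,\frac{\cc_0\,\eta\,m(L)}k\;\Q(E,\ D>L)-g^{-25}.$$
\item[\rm(ii)] If $E$ depends only on $\inj(x)\wedge w$ and $\inj(y)\wedge w$, and $\cc(x)\leq\cc_0$ on $E$, then
$$\Q\big(E,\ d(y,Z)\geq0.6\Lambda,\ L-\eta<D\leq L\big)\leq(1+C\eta)\,\frac{\cc_0\,\eta\,m(L)}k\;\Q(E,\ D>L-\eta)+g^{-25}.$$
\end{enumerate}
\end{proposition}

Before the proof, we compute the two volumes whose ratio gives the constant. Set $r=L/2$. A unit vector $u$ \emph{sees $x$ on the left} with coordinates $(r_1,\theta_1,\varphi_1)$ if the geodesic leaving its base point at angle $\pi/2+\theta_1$ from $u$ reaches $x$ at time $r_1$, and the reversed arc leaves $x$ in the direction $\varphi_1$. Seeing $y$ \emph{on the right} with coordinates $(r_2,\theta_2,\varphi_2)$ is defined in the same way, with the angle $-\pi/2+\theta_2$. In either system of local coordinates, the Liouville measure is $\sinh r_i\,\mathrm dr_i\,\mathrm d\theta_i\,\mathrm d\varphi_i$. Moving $u$ by $O(\eta^2)$ changes its coordinates by $O(\eta^2)$.

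For a real constant $a$, consider the conditions
\begin{equation}\label{eq:window}
|r_1-r|,\ |\theta_1|,\ |\theta_2|\leq\eta+a\eta^2,\qquad L-\eta-a\eta^2\leq r_1+r_2\leq L+a\eta^2.
\end{equation}
If $\varphi_1$ and $\varphi_2$ range over proportions $\cc_1$ and $\cc_2$ of the circle, the parameters satisfying \eqref{eq:window} have volume
\begin{equation}\label{eq:apart}
(1+O(\eta))\,(2\pi)^2\cc_1\cc_2\,\frac{e^L}4\,(2\eta)^3\eta=(1+O(\eta))\,8\pi^2\cc_1\cc_2\,e^L\eta^4.
\end{equation}

Next let $\alpha$ be an oriented arc of length $L+O(\eta)$. Consider the vectors of $T^1\H$ that see the initial point of $\wt\alpha$ on the left and its final point on the right, with $|r_1-r|,|\theta_1|,|\theta_2|\leq\eta+a\eta^2$. Let $\mathcal B_a(\alpha)$ be their projection to $T^1S$. Their base points are within $O(\eta)$ of the midpoint of $\alpha$, and the law of cosines gives
\begin{equation}\label{eq:cos}
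\ell(\alpha)=r_1+r_2+O(\eta^2).
\end{equation}
Let $(s,n)$ be the Fermi coordinates of the base point along $\wt\alpha$, so that the area element is $\cosh n\,\mathrm ds\,\mathrm dn$. Then $r_1=s+O(\eta^2)$ and
$$|\theta_1-\theta_2|=\arctan\frac{\sinh|n|}{\tanh s}+\arctan\frac{\sinh|n|}{\tanh(\ell(\alpha)-s)}=(2+O(\eta))|n|.$$
Rotating the vector shifts $\theta_1$ and $\theta_2$ by the same amount. On a tame surface we thus have
\begin{equation}\label{eq:box}
\mathrm{vol}(\mathcal B_a(\alpha))=(1+O(\eta))\,\tfrac12(2\eta)^3=(1+O(\eta))\,4\eta^3.
\end{equation}

\subsection{Bringing two balls together}

\begin{proof}[Proof of Proposition \ref{prop:layer} (i)]
Fix a regular surface and marked points for which $E\cap\{D>L\}$ holds. Statements about $y'$ below are to be ignored if $E\in\mathcal F$.

\emph{Choice of $u$ and $u'$.} Let $u$ see $x$ on the left and let $u'$ see $y$ on the right. We require that their coordinates satisfy \eqref{eq:window} with $a=-C_1$, for a large constant $C_1$, and that $\varphi_1$ and $\varphi_2$ are at distance at least $\eta$ from the directions that are not free. Lift the two arcs to $[\wt x,\wt z]$ and $[\wt y,\wt z']$. We also impose the following conditions, and their analogues for $(\wt y,\wt z')$:
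\begin{enumerate}
\item[(a)] $d(\wt z,\wt p)\geq r+w/2$ for every lift $\wt p$ of $x$ or $y$ such that $d(\wt x,\wt p)>w$;
\item[(b)] $d(z,x_i)\geq r-w/2$ for every $i$, and $d(z,y')\geq r+2w$;
\item[(c)] $d(z,Z)\geq50w$ and $d(z,z')\geq50w$.
\end{enumerate}
By Lemma \ref{lem:dir}, this discards a set of pairs $(\varphi_1,\varphi_2)$ of measure $O(\eta)$. We use the lemma with $t_1=w$ for (a), with $t_1=0$ and $t_1=3w$ for (b), and with $t_1=0$ for (c), after covering $Z$ by $Ce^{40w}$ unit balls. By (a) and freeness, $\wt x$ is the unique lift of $x$ nearest to $\wt z$, and similarly for $y$. So $(u,u')$ determines its coordinates, and \eqref{eq:apart} shows that the retained pairs have volume at least $(1-C\eta)8\pi^2\cc_0e^L\eta^4$.

\emph{Choice of $\gamma$.} Fix a retained pair. By \eqref{eq:K} and Lemma \ref{lem:avoid}, pairs of bridges of total mass at least $1-C\eta$ give an isolated geodesic $\gamma$ such that:
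\begin{enumerate}
\item[(a$'$)] every lift of $x$ or $y$ within distance $r+1$ of $\wt\gamma_z$ is within distance $w$ of $\wt x$, and similarly for $\wt\gamma_{z'}$ and $\wt y$;
\item[(b$'$)] $d(x_i,\gamma)\geq r-w$ for every $i$, and $d(y',\gamma)\geq r+3w/2$.
\end{enumerate}
Let $S'$ be the surface obtained by applying $\tau$. By (b$'$), the variables generating $\mathcal F$ are unchanged, and an arc from $x'$ to $y'$ that meets $\gamma$ has length at least $L+w/2>L'$. So $E$ holds in $S'$.

\emph{The new arc.} The segment from $\wt x$ to the center of $\wt\gamma_z$ meets no other lift of $\gamma$. Indeed, by (b$'$), such an intersection would be within distance $w+1$ of $\wt\gamma_z$, contradicting isolation. The same holds for $\wt y$. Therefore, in $S'$, the vector $v$ sees $x$ on the left and $y$ on the right, with coordinates within $O(\eta^2)$ of those we chose. Let $\alpha$ be the arc of $S'$ homotopic to the concatenation of these two segments. By \eqref{eq:cos}, we have $L-\eta<\ell(\alpha)\leq L$ if $C_1$ is large enough, and then $v\in\mathcal B_0(\alpha)$.

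We claim that $\alpha$ is the unique shortest nonconstant arc from $x$ to $y$ in $S'$, up to reversal if $k=2$. Consider first an arc of $S$ of length at most $r+1$ from $x$ or $y$ to a point $q\in\gamma_z$, and lift it so that it ends at $\wt q\in\wt\gamma_z$. By (a$'$), it starts within distance $w$ of $\wt x$. Hence it comes from $x$ and arrives from the left. The line containing $\wt\gamma_z$ is seen from $\wt x$ in directions within $O(e^{-r})$ of $\varphi_1$, which are free. So the arc has length at least $d(\wt x,\wt q)\geq r-1$, with equality in the first bound only if it lifts to $[\wt x,\wt q]$. In particular, $\wt q$ is within $O(1)$ of the center of $\wt\gamma_z$. Symmetric statements hold for $q\in\gamma_{z'}$, with $y$ and the right side.

Now let $\alpha'$ be a nonconstant arc of $S'$ from $x$ to $y$ with $\ell(\alpha')\leq L$. It meets $\gamma$, because $D>L$ in $S$. Its portions before the first intersection and after the last one have length at least $r-1$. By isolation, it crosses $\gamma$ exactly once, and both portions have length at most $r+1$. The preceding paragraph applies to them, and the triangle inequality in the universal cover of $S'$ gives $\ell(\alpha')\geq\ell(\alpha)$. Equality holds only if $\alpha'$, oriented from left to right, is $\alpha$. This proves the claim.

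\emph{Counting.} The image under $\tau$ of the configurations just described has the following properties: $E$ holds, $L-\eta<D\leq L$, there are exactly $k$ shortest oriented arcs, and $v$ belongs to $\mathcal B_0(\alpha)$ for one of them. On a regular surface, the last condition has $\nu_{S'}$-mass at most $(1+C\eta)\,k\cdot4\eta^3\cdot2\pi A$, by \eqref{eq:nu} and \eqref{eq:box}. Proposition \ref{prop:switch} now gives
$$(1-C\eta)\,8\pi^2\cc_0e^L\eta^4\;\Q(E,\ D>L,\ S\text{ regular})\leq8\pi kA\eta^3\;\Q(E,\ L-\eta<D\leq L)+g^{-26}.$$
We divide by $8\pi kA\eta^3$ and use \eqref{eq:Q}.
\end{proof}

\subsection{Taking two balls apart}

\begin{proof}[Proof of Proposition \ref{prop:layer} (ii)]
Fix a regular surface and marked points in the event on the left-hand side, and let $\alpha$ be a shortest nonconstant arc from $x$ to $y$. Both halves of $\alpha$ are minimizing. Choose $u$ in $\mathcal B_0(\alpha)$ or, if $k=2$, in the union of this set and the corresponding set for the reversed loop. These two sets are disjoint. We have $d(z,\{x,y\})\geq r-1$, and $d(z,Z)\geq50w$ because $d(y,Z)\geq0.6\Lambda$.

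Choose $u'$ so that $z'$ is at distance at least $0.8\Lambda$ from $x$, $y$ and $z$, and at least $50w$ from $Z$. This excludes an area $O(g^{0.8})$. By \eqref{eq:box}, the pairs $(u,u')$ have volume at least $(1-C\eta)8\pi kA\eta^3$. For each of them, \eqref{eq:K} and Lemma \ref{lem:avoid} show that pairs of bridges of mass at least $1-C\eta$ give an isolated geodesic $\gamma$ such that
$$d(\{x,y\},\gamma)\geq r-w/2,\qquad d(\{x,y\},\gamma_{z'})\geq0.7\Lambda.$$

Let $S''$ be the surface obtained by applying $\tau^{-1}$. The event $E$ and the free directions at $x$ are unchanged. Consider a nonconstant arc from $x$ to $y$ in $S''$. If it avoids $\gamma$, its length exceeds $L-\eta$. If it meets $\gamma$ at least twice, its length is at least $2(r-w/2)+2w>L$. If it meets $\gamma$ once, the crossing corresponds to two points of $\gamma$ in $S$ whose parameters differ by $T+O(\eta^2)$. One of them belongs to $\gamma_{z'}$, so the length is at least $r-w/2+0.7\Lambda>L$. Hence $D>L-\eta$ in $S''$.

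As in the proof of (i), isolation shows that the two segments along which $v$ sees $x$ and $y$ in $S$ meet $\gamma$ only at their common endpoint. So, in $S''$, the vector $v$ sees $x$ on the left and $v'$ sees $y$ on the right. By \eqref{eq:cos}, their coordinates satisfy \eqref{eq:window} for some constant $a$.

Moreover, $\varphi_1$ is within $\eta$ of a free direction. To see this when $\inj(x)\leq w/2$, let $\psi$ be the angle at $x$ between $\alpha$ and either end of the shortest loop. Since $\alpha$ is minimizing up to time $r-1$, we have $\cos\psi\leq\tanh(\inj(x))\coth(r-1)$. This gives $\psi\geq\arccos\tanh\inj(x)-Ce^{-r}$.

By \eqref{eq:nu} and \eqref{eq:apart}, these conditions on $(v,v')$ have $\nu_{S''}$-mass at most $(1+C\eta)8\pi^2\cc_0e^L\eta^4$ when $S''$ is regular. We conclude from Proposition \ref{prop:switch} and \eqref{eq:Q} as in the proof of (i).
\end{proof}

\subsection{Summing over layers}

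\begin{proposition}\label{prop:tail}
Fix $B>0$. The following bounds hold uniformly in $E$ and in $L$ such that $\Lambda^{-1}\leq m(L)\leq B\Lambda$.
\begin{enumerate}
\item[\rm(i)] If $E$ is a stable event on which $\cc(x)\cc(y)\geq\cc_0$, then
$$\Q(E,\ D>L)\leq(1+o(1))\,e^{-\cc_0m(L)/k}\,\Q(E)+g^{-24}.$$
\item[\rm(ii)] Let $E=\{\cc(x)=1\}$ and $\cc_0=1$. Alternatively, if $k=1$, let $E=\{\inj(x)\in I\}$ for an interval $I\subset[\sigma/2,2]$ of length at most $\eta$, and let $\cc_0=\frac2\pi\arctan\sinh(\inf I)$. Then
$$\Q(E,\ \cc(y)=1,\ D>L)\geq(1-o(1))\,e^{-\cc_0m(L)/k}\,\Q(E)-g^{-20}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Set $L_j=L_0+j\eta$, where $L_n=L$ and $L_0$ is within $\eta$ of $\Lambda-3\log\Lambda$. All the $L_j$ are admissible, and $n\pl1$. Let $a_j=(1+O(\eta))\cc_0\eta\,m(L_j)/k$. Since $\eta\,m(L)^2\to0$, we have, uniformly in $0\leq i\leq j\leq n$,
\begin{equation}\label{eq:prod}
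\prod_{i<l\leq j}(1\pm a_l)=(1+o(1))\exp\big(\pm\cc_0(m(L_j)-m(L_i))/k\big).
\end{equation}

(i) By Proposition \ref{prop:layer} (i), the numbers $q_j=\Q(E,D>L_j)$ satisfy $(1+a_j)q_j\leq q_{j-1}+g^{-25}$. Since $m(L_0)\to0$, the bound follows from \eqref{eq:prod}. It holds in fact at every $L_j$.

(ii) Set $E'=E\cap\{\cc(y)=1\}$ and $q_j=\Q(E',D>L_j)$. We first note that $q_0\geq(1-o(1))\Q(E)-g^{-30}$. For $k=1$, this holds because, on a regular surface, the ball of radius $L_0$ about $x$ and the set $\{\cc<1\}$ have area $o(g)$. For $k=2$, Lemma \ref{lem:thin} gives $\Q(D\leq L_0)=O(1/\Lambda)$, and $\Q(E)$ is bounded away from $0$.

Next we remove the condition on $d(y,Z)$ in Proposition \ref{prop:layer} (ii). Let $p$ be a marked point other than $x$ and $y$, and set
$$E''=E'\cap\{\inj(p)\leq10w,\ d(y,p)\leq0.65\Lambda\}\in\mathcal F.$$
Integrating over $y$ and then over $p$ on a regular surface gives $\Q(E'')\leq g^{-1.3}\Q(E)+g^{-30}$. If $E'$ holds and $d(y,Z)<0.6\Lambda$, then $E''$ holds for all $p$ in a ball of radius $1$. Applying (i) to $E''$, we get
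$$\Q\big(E',\ d(y,Z)<0.6\Lambda,\ D>L_j\big)\leq Cg\,\Q(E'',\ D>L_j)\leq g^{-1/4}e^{-\cc_0m(L_j)/k}\,\Q(E)+g^{-22}.$$
Since $\cc(x)\leq\cc_0+\eta$ on $E$, Proposition \ref{prop:layer} (ii) now gives
$$q_j\geq(1-a_j)q_{j-1}-g^{-1/4}e^{-\cc_0m(L_{j-1})/k}\,\Q(E)-2g^{-22}.$$
We iterate this inequality and use \eqref{eq:prod}. The middle terms contribute at most $2ng^{-1/4}e^{-\cc_0m(L)/k}\Q(E)$ in total, and the result follows.
\end{proof}

\section{Application to extremal distances}\label{sec:appl}

\subsection{A second moment estimate}

\begin{lemma}\label{lem:second}
Let $\ve>100\kappa$, and let $L$ satisfy $m(L)\geq\Lambda^{-1}$. Let $x$ and $y$ be two different marked points.
\begin{enumerate}
\item[\rm(a)] If $m(L)\leq(2-\ve)\Lambda$ and $X=\P(\cc(x)=\cc(y)=1,\ d(x,y)>L\mid S)$, then $\Q[(e^{m(L)}X-1)^2]\to0$.
\item[\rm(b)] If $m(L)\leq(2-\ve)\Lambda$ and $X=\P(2\inj(x)>L\mid S)$, then $\Q[(e^{m(L)/2}X-1)^2]\to0$.
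\item[\rm(c)] Let $E=\{\inj(x)\in I\}$ and $\cc_0$ be as in Proposition \ref{prop:tail} (ii). If $\cc_0m(L)\leq(1-\ve)\Lambda$ and $X=\P(\cc(y)=1,\ d(x,y)>L\mid S,x)$, then, uniformly in $I$,
$$\Q\big[(e^{\cc_0m(L)}X-1)^2\,\mathbf 1_E\big]\leq o(1)\,\Q(E)+g^{-15}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
In case (b) we set $y=x$, and in cases (a) and (b) we let $E$ be the whole space and $\cc_0=1$. Write $\pi_0=e^{-\cc_0m(L)/k}$. Since $\Q(\cc(x)<1)\to0$, Proposition \ref{prop:tail} gives in all three cases
$$\Q[X\mathbf 1_E]=(1+o(1))\,\pi_0\,\Q(E)+O(g^{-20}).$$

The quantity $\Q[X^2\mathbf 1_E]$ is the mass of the event that $E$ holds and that two pairs $(x,y)$ and $(x',y')$ both satisfy the condition defining $X$. Here $y'$ is a new marked point, and $x'$ is another new point in case (a), equals $y'$ in case (b), and equals $x$ in case (c).

On the event $F=\{d(y',\{x,y\})\geq3w\}$, we apply Proposition \ref{prop:tail} (i) first to $(x,y)$, with a stable event of the form \eqref{eq:spect}, and then to $(x',y')$. This bounds the contribution of $F$ by $(1+o(1))\pi_0^2\,\Q(E\cap F)+3g^{-24}$. In case (a), we argue in the same way on $F^c\cap\{d(x',\{x,y\})\geq3w\}$, exchanging $x'$ and $y'$.

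On the remaining event, each new point is within distance $3w$ of $\{x,y\}$. Given $(S,x,y)$, this has probability $O(e^{6w}g^{-2})$ in case (a) and $O(e^{3w}g^{-1})$ in the other cases. Under our assumptions, this probability is $o(\pi_0)$. Hence
$$\Q[X^2\mathbf 1_E]\leq(1+o(1))\,\pi_0^2\,\Q(E)+O(g^{-20}).$$
Since $\pi_0\geq g^{-2}$, the lemma follows by expanding the square.
\end{proof}

\subsection{Proof of the theorems}

By \eqref{eq:Q} and (F3), in order to show that an event has $\P$-probability tending to $0$, it is enough to show that, for every $\sigma$ and some $\kappa$, its $\Q$-mass tends to $0$. We will also use the fact that a ball of fixed radius in a tame surface has area bounded below.

\begin{proof}[Proof of Theorem \ref{thm:typ}]
For $L=\log(4g)+t$, we have $m(L)\to e^t$. The result follows from Lemma \ref{lem:second} (a), since the set $\{\cc<1\}$ has area $o(g)$ on a regular surface.
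\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Fix $\ve\in(0,1)$ and take $\kappa<\ve/100$. If $m(L)=(2-\ve)\Lambda$, Lemma \ref{lem:second} (b) shows that $\Q(\max\inj\leq L/2)\to0$.

If $m(L)=(2+\ve)\Lambda$, Proposition \ref{prop:tail} (i) with $k=2$ and $E=\{\cc(x)=1\}$ gives $\Q(2\inj(x)>L)=o(1/g)$. When $\max\inj>L/2+\ve$, the set $\{2\inj>L\}$ contains a ball of radius $\ve$. Hence $\Q(\max\inj>L/2+\ve)\to0$. It remains to note that $m(L)=2\Lambda$ for $L=\log(8g\log g)+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diam}]
Set $\cc_*=\frac2\pi\arctan\sinh(\sys/2)$ and
$$\mu=\max\{2,1/\cc_*\}=\tfrac14e^{\mathsf d(\sys)}.$$
We have to prove that $m(\diam)/(\mu\Lambda)\to1$ in probability. The variable $\mu$ is bounded on $\{\sys\geq\sigma\}$, so its range can be covered by finitely many short intervals. It thus suffices to show that, for every fixed $a\geq2$ and $\ve\in(0,1/4)$,
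\begin{align}
\Q\big(\mu\leq a,\ m(\diam)>e^{2\ve}(1+\ve)a\Lambda\big)&\longrightarrow0,\label{eq:up}\\
\Q\big(\mu\geq a,\ m(\diam)\leq(1-2\ve)a\Lambda\big)&\longrightarrow0.\label{eq:low}
\end{align}
We take $\kappa<\min\{\ve,1/a\}/100$.

Let us prove \eqref{eq:up}. Define $L$ by $m(L)=(1+\ve)a\Lambda$. The event $\{\mu\leq a\}$ belongs to $\mathcal F$, and on this event $\cc\geq\cc_*\geq1/a$ everywhere. For $j\in\{0,1,2\}$, let $E_j$ be the part of this event where exactly $j$ of the two points $x,y$ satisfy $\cc<1$. Then $\Q(E_j)\leq C(e^{40w}/g)^j$, and $\cc(x)\cc(y)\geq a^{-j}$ on $E_j$. By Proposition \ref{prop:tail} (i),
$$\Q(\mu\leq a,\ d(x,y)>L)\leq C\big(g^{-2-2\ve}+g^{-2-\ve+40\kappa}+g^{-2-1/a+80\kappa}\big)=o(g^{-2}).$$
If $\diam>L+2\ve$, then $d(x,y)>L$ for all $x$ and $y$ in two balls of radius $\ve$. Given $S$, this event has probability at least a constant times $g^{-2}$, and \eqref{eq:up} follows.

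Let us turn to \eqref{eq:low}, and define $L$ by $m(L)=(1-2\ve)a\Lambda$. For $a=2$, the claim follows from Lemma \ref{lem:second} (a), since $X=0$ when $\diam\leq L$. Suppose that $a>2$, and consider the event
$$E=\{\cc(x)\leq(1+\ve)/a\}.$$
On this event $\inj(x)\leq2$, so $\Q(E)\leq C/g$ by Lemma \ref{lem:thin}. We split $E$ into $O(1/\eta)$ events of the form $\{\inj(x)\in I\}$, with $I$ of length at most $\eta$. Lemma \ref{lem:second} (c) applies to each of them, because $(1+\ve)(1-2\ve)\leq1-\ve$. Summing the resulting bounds, we obtain
$$\Q(E,\ \diam\leq L)\leq o(1)\,\Q(E)+g^{-14}=o(1/g).$$
On the other hand, if $\mu\geq a$ then $\cc_*\leq1/a$, and $E$ holds whenever $x$ is within distance $\ve/a$ of a shortest closed geodesic. Given $S$, this has probability at least a constant times $1/g$. This proves \eqref{eq:low}, and hence the first assertion of the theorem.

Finally, $\mathsf d$ is continuous, and for $t\geq\log8$ the condition $\mathsf d(s)\leq t$ is equivalent to $s\geq s(t)$. The second assertion therefore follows from (F3).
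\end{proof}

\end{document}
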